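\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bE}{\mathbb E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\fc}{\mathfrak c}
\newcommand{\Pos}{\mathrm{Pos}^{\mathsf{spin}}}
\newcommand{\rR}{\mathrm R^{\mathsf{spin}}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\vol}{\operatorname{vol}}
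\newcommand{\Flux}{\operatorname{Flux}}

\title{Modular symbols and the Stolz sequence:\\ positive scalar curvature beyond the index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that index theory does not classify metrics of positive scalar curvature, even rationally and even for abelian fundamental groups. For an odd prime $p$, lens spaces span a subgroup of rank at least $p^2/24-O(p)$ in the bordism group $\Pos_3(B\bZ/p)$, whereas rho invariants detect rank at most $p-1$. It follows that Stolz's index map for $\bZ^{n-4}\times\bZ/p$ has a kernel of rank at least $p^2/24-O(p)$ in dimension $n$, for $4\le n\le 11$. The new invariants are modular symbols. They come from a fixed point formula for isometries of large prime order of spin $4$-manifolds, whose only curvature hypothesis is positivity of the scalar curvature.
\end{abstract}
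\maketitle

\section{Introduction}

The classification of metrics of positive scalar curvature (psc) on spin manifolds is organized by the exact sequence of Stolz \cite{St1,St2},
\[
\cdots\to\Omega^{\mathsf{spin}}_n(B\pi)\to\rR_n(B\pi)\to\Pos_{n-1}(B\pi)\to\Omega^{\mathsf{spin}}_{n-1}(B\pi)\to\cdots .
\]
Here $\Pos_*$ is the bordism group of psc spin manifolds. For $n\ge6$ the group $\rR_n(B\pi)$ acts freely and transitively on the concordance classes of psc metrics on any closed connected psc spin $(n-1)$-manifold with fundamental group $\pi$. Lower bounds for these groups come from the index map $\Ind\colon\rR_n(B\pi)\to KO_n(C^*_r\pi)$ and from the map $\rho$ from $\Pos_{n-1}(B\pi)$ to the Higson--Roe structure group; see \cite{BG,PS,XYZ}. Botvinnik, Piazza and Rosenberg \cite{BPR} construct a spin$^c$ version of this theory. For $\pi=\bZ/p$ they identify the target of $\rho$ in odd degrees with $\bZ[1/p]^{p-1}$, and they note the lack of any method going beyond such lower bounds.

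The basic question, which goes back to Stolz, is whether the index sees everything. Schick's example \cite{Sch} puts torsion in the kernel of $\Ind$, and Frenck and Hertl \cite{FH} exploit such classes systematically. These classes come from closed manifolds. To our knowledge, no element of infinite order in the kernel was known for a group satisfying the Baum--Connes conjecture. We show that the index can miss almost all of the rank.

\begin{thmA}
Let $p$ be an odd prime. The round lens spaces with fundamental group $\bZ/p$ generate a subgroup of $\Pos_3(B\bZ/p)$ of rank at least $p^2/24-O(p)$.
\end{thmA}

There are fewer than $p^2$ generators, so the order of growth is optimal.

\begin{thmB}
Let $4\le n\le11$ and $\pi=\bZ^{n-4}\times\bZ/p$. The kernels of $\Ind$ on $\rR_n(B\pi)$ and of $\rho$ on $\Pos_{n-1}(B\pi)$ both have rank at least $p^2/24-O(p)$.
\end{thmB}

\begin{thmC}
Let $p$ be a large prime and $5\le d\le10$. Every closed connected psc spin $d$-manifold with fundamental group $\bZ^{d-3}\times\bZ/p$ carries infinitely many pairwise non-concordant psc metrics all of whose index differences vanish.
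\end{thmC}

To describe the invariants, call $f\colon\bF_p^2\to\mathbb Q$ a \emph{modular symbol} if
\begin{equation}\label{eq:manin}
f(a,b)=f(b,a)=-f(-a,b),\qquad f(a,b)+f(b,c)+f(c,a)=0\quad\text{when }a+b+c=0 .
\end{equation}
These are a form of Manin's relations \cite{Ma} for the modular curve $X_1(p)$. Call $f$ \emph{$N$-generic} if $f(a,b)=0$ whenever $ka+lb=0$ for integers with $0<\max(|k|,|l|)\le N$. At an isolated fixed point of $\bZ/p$ on an oriented $4$-manifold, the oriented tangent space is $\bC^2$ with two weights $a,b$, and $f(a,b)$ is well defined.

\begin{thmD}
There is an absolute constant $N$ with the following property. Let $\bZ/p$ act isometrically on a closed connected psc spin $4$-manifold, preserving the orientation and the spin structure, with isolated fixed points of weights $(a_j,b_j)$. Then $\sum_jf(a_j,b_j)=0$ for every $N$-generic modular symbol $f$.
\end{thmD}

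The idea of evaluating modular symbols on fixed point data is due to Kontsevich, Pestun and Tschinkel \cite{KPT}, who obtained equivariant birational invariants in this way; see also \cite{Zh}.

Here is the plan. Near a fixed point the orbits of $\bZ/p$ fill out $2$-tori, whose shapes trace a path in the modular curve. We follow these paths to larger and larger scales. At each scale, the places that look like $\bR^4$ with orbits filling out parallel planes form a surface (Section \ref{sec:surface}), and we must show that nothing is lost at its boundary. Scalar curvature gives no control of distances, so ``looks like'' is measured with heat kernels (Section \ref{sec:flat}). In Section \ref{sec:strip} an index argument produces almost parallel spinors somewhere along every long path in the surface. Section \ref{sec:flux} deduces that the relevant boundary curves can be taken short, and proves Theorem D. Section \ref{sec:appl} derives the other theorems from it.

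Several tools are borrowed. We use twisting by bundles of small curvature \cite{GL}, semigroup domination \cite{HSU}, the interpolation argument of \cite{BL}, and minimal cuts as in \cite{Pa}. Describing limits through heat kernels is in the spirit of \cite{Ba}. The constant $N$ is not effective. Our results say nothing about the trivial group, about the groups obtained by inverting the Bott manifold, or about the spin$^c$ groups of \cite{BPR}.

\section{Applications to the Stolz sequence}\label{sec:appl}

In this section we assume Theorem D.

\begin{proof}[Proof of Theorem A]
The functions with the two symmetries in \eqref{eq:manin} form a space of dimension $p^2/8+O(p)$. The three-term relation is unchanged by permuting $(a,b,c)$ or changing all signs, so it imposes at most $p^2/12+O(p)$ conditions. Genericity imposes $O(p)$ more. Thus the $N$-generic symbols form a space of dimension at least $p^2/24-O(p)$.

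Let $L(a,b)$ be the lens space with weights $a,b$ and its unique spin structure. Suppose that $\sum n_j[L(a_j,b_j)]=0$ in $\Pos_3(B\bZ/p)$. The $p$-fold cover of a psc null-bordism is bounded by round spheres with linear actions. Cap them with rotationally symmetric psc discs. Theorem D, applied to the components containing fixed points, gives $\sum n_jf(a_j,b_j)=0$. So $[L(a,b)]\mapsto f(a,b)$ is a well-defined homomorphism for each $N$-generic $f$.
\end{proof}

The next lemma is Schoen--Yau descent \cite{SY} for bordisms; compare \cite{BK}. We use the following regularity theorem \cite{Sm,CMS,CMSW}: on a closed oriented Riemannian manifold of dimension at most $11$, after a $C^\infty$-small change of metric, a given integral homology class of codimension one has a smooth area-minimizing representative.

\begin{lemma}\label{lem:descent}
Let $V\to B\pi$ be a closed spin manifold of constant scalar curvature $R_V>0$, with $3\le\dim V\le9$. If $V\times S^1$ vanishes in $\Pos_*(B\pi\times S^1)$, then $V$ vanishes in $\Pos_*(B\pi)$.
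\end{lemma}

\begin{proof}
Double a null-bordism along a cylinder $V\times S^1\times[0,T]$. After an arbitrarily small perturbation, take a smooth minimizer $W$ dual to the map to $S^1$. Compare $W$ with a fixed hypersurface that is a product along the cylinder. Its excess over the calibration $\vol_V\wedge dt$ on the cylinder is then bounded independently of $T$. As $T\to\infty$ we find segments of length tending to infinity on which the excess tends to zero. By Allard's theorem $W$ converges there, smoothly and with multiplicity one, to $V\times\bR$.

Stability bounds $-2\Delta+R_W$ below by a fixed positive constant, and so also the conformal Laplacian $L$. Cut $W$ in such a segment, keep one half, and deform it slightly to have an exact end $V\times[0,\infty)$. A slowly varying partition of unity shows that $L$ remains strictly positive. The bounded solution of $Lu=R_V$ is positive and tends to $1$ exponentially along the end. Make it equal to $1$ far out and use it as a conformal factor. This gives a psc spin null-bordism of $V$ over $B\pi$.
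\end{proof}

\begin{proof}[Proof of Theorems B and C]
By Theorem A and Lemma \ref{lem:descent}, the classes $L(a,b)\times T^{n-4}$ span a subgroup of $\Pos_{n-1}(B\pi)$ of rank at least $p^2/24-O(p)$. The rank of $\Omega^{\mathsf{spin}}_{n-1}(B\pi)$ is independent of $p$, so the same bound holds for $\rR_n(B\pi)$. The targets of $\Ind$ and $\rho$ have rank $O(p)$. This proves Theorem B. For Theorem C, let $\ker\Ind$ act on one concordance class.
\end{proof}

\section{Almost parallel spinors and flat charts}\label{sec:flat}

\noindent\textbf{Notation.} From now on $M$ is a closed connected spin $4$-manifold with scalar curvature $R>0$, Dirac operator $D$ and half-spinor bundles $S^\pm$. The kernel of $P_t=e^{t\Delta}$ is $p_t$, and $\mu_t^x=p_t(x,\cdot)\vol$. We write $X_t$ for Brownian motion with generator $\Delta$, $\tau_J$ for its entry time into $J$, and $\cG=(1-\Delta)^{-1}$. The norm of a measure is its total variation. The letters $C,c$ denote positive constants, absolute unless a subscript says otherwise.

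\smallskip
We shall use the following inequality for functions $V,h\ge0$ with $h\le1$:
\begin{equation}\label{eq:form}
\cG V\le\epsilon h\quad\Longrightarrow\quad\int Vu^2\le2\epsilon\int(|\nabla u|^2+hu^2).
\end{equation}
It follows from $\int(-\Delta w/w)u^2\le\int|\nabla u|^2$ with $w=\cG V+\epsilon$.

Let $\cG_r^\pm$ be the kernel of $(1+r^2D^2)^{-1}$ on $S^\pm$. Its values are quaternion-linear, hence conformal. Put
\[
Q_r^\pm(x)=1-\int|\cG_r^\pm(x,y)|\,dy .
\]
Let $\cT_t$ be parallel transport back along $X$, multiplied by $\exp(-\frac14\int_0^tR(X_s)ds)$. By the Lichnerowicz and Feynman--Kac formulas, $\cG_r^\pm\varphi(x)=\bE_x\cT_T\varphi(X_T)$, where $T$ is an exponential time of mean $r^2$. The Markov property shows that $Q_r^\pm\in[0,1]$ is nondecreasing in $r$, and that
\begin{equation}\label{eq:super}
Q_1^\pm(x)\ge\bE_x\,e^{-\tau}Q_1^\pm(X_\tau)\quad\text{for every stopping time }\tau .
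\end{equation}

The index argument will give spinors that are almost parallel only on a cover of an open set.

\begin{definition}
A \emph{twist} consists of an open set $\Omega\subset M$, a normal covering $\widehat\Omega\to\Omega$, and at most four smooth functions $\rho_j\ge0$ on $\Omega$ with $\sum\rho_j^2=1$. The covering is to be trivial over each $\{\rho_j>0\}$. The \emph{constant} of the twist, $\sup\cG\bigl(1_\Omega\sum(|\nabla\rho_j|^2+|\Delta\rho_j|)\bigr)$, is to be at most $10^{-2}$.

A point $x\in\Omega$ is \emph{$\eta$-coherent} for $S^\pm$ if there are a unit spinor $\varphi_0\in S^\pm_x$ and a section $\varphi$ of $S^\pm$ over $\widehat\Omega$, with $|\varphi|\le1$, such that
\[
\bE_x\Bigl[e^{-\tau}+\int_0^\tau e^{-t}\bigl(|\nabla\varphi|^2+R|\varphi|^2+|\cT_t\varphi-\varphi_0|^2\bigr)(\widehat X_t)\,dt\Bigr]\le\eta .
\]
Here $\tau$ is the exit time from $\Omega$ and $\widehat X$ is the lifted path.
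\end{definition}

For the trivial twist $\widehat\Omega=M$, every $x$ is $CQ_1^\pm(x)$-coherent. To see this, put $w=\cG(\cdot,x)$ and $\varphi=\cG_1^\pm(\cdot,x)\varphi_0/w$, and use
\[
(1-\Delta)(w|\varphi|^2)=\delta_x-2w|\nabla\varphi|^2-\tfrac12Rw|\varphi|^2,\qquad
\bE\langle\cT_T\varphi,\varphi_0\rangle=\int w|\varphi|^2\ge(1-Q_1^\pm(x))^2 .
\]
For any twist, the Markov property shows that if $x$ is $\eta$-coherent and $t$ is uniform in $[s,s+1]$, then $X_t$ is $\sqrt\eta$-coherent with probability at least $1-C_s\sqrt\eta$.

Consider now a sequence of pointed manifolds with twists. We pass to the ultraproduct and omit the index. Bounded sequences of numbers are replaced by their ultralimits, and measures by Loeb measures \cite{Lo}. A point is \emph{coherent} if it is $\eta$-coherent for both $S^+$ and $S^-$, with $\eta\to0$. It is \emph{regular} if, for some $j$, the limiting probability of leaving $\{\rho_j>0\}$ by time $t$ tends to zero with $t$. Almost every point on the path from a coherent point is coherent and regular. Regularity follows from It\^o's formula for $\rho_j(X_t)$ and the bound on the constant of the twist.

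\begin{theorem}[Flat Limit Theorem]\label{thm:flat}
Let $x$ be coherent and regular. There are a sequence of numbers $v>0$, a closed group $\Gamma\subset\mathrm{Isom}^+(\bR^4)$, a measurable set $Y\ni x$ and a map $\xi\colon Y\to\bR^4/\Gamma$ with the following properties, where $\gamma_t$ is the heat kernel of $\bR^4/\Gamma$.
\begin{enumerate}
\item The map $\xi$ sends $\vol/v$ to the quotient measure. For all $y\in Y$ and $t>0$, the measure $\mu_t^y$ has density $\gamma_t(\xi y,\xi\,\cdot)1_Y$.
\item An isometry $g$ with $gY\cap Y\ne\emptyset$ induces an isometry of $\bR^4/\Gamma$.
\item If $\Gamma$ is discrete, $\xi$ preserves orientation. That is, for compactly supported smooth $F\colon\bR^4/\Gamma\to\bR^4$, the Jacobian of $P_t(F\circ\xi)$ is almost everywhere that of $\gamma_t*F$, composed with $\xi$.
\item For $\delta>0$ there is $C_\delta$ such that $Q_r^\pm(y)\le\delta$ whenever $\xi y$ is the center of an embedded Euclidean $4$-ball of radius $C_\delta r$. For the trivial twist, $\Gamma$ consists of translations and $Q_r^\pm=0$ on $Y$.
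\item If $Q_1^+(y)=0$ and $\mu_s^y(Y)>0$ for some $s>0$, there is $y'\in\bR^4/\Gamma$ such that each $\mu_t^y$ has density $\gamma_t(y',\xi\,\cdot)1_Y$.
\end{enumerate}
\end{theorem}

The proof is in Appendix \ref{app}. We return to a single manifold.

\begin{definition}
A point $z$ is \emph{$K$-flat at scale $1$} if there are $v>0$, a set $Y\ni z$ and a map $\xi\colon Y\to\bR^4$ with $\xi z=0$, called a \emph{chart}, such that:
\begin{enumerate}
\item[(a)] $\xi_*\vol/v$ agrees with Lebesgue measure, up to relative error $1/K$, on each cube of the grid of mesh $K^{-3}$ in the ball of radius $K^3$;
\item[(b)] if $y\in Y$ and $|\xi y|\le K$, then $Q_K^\pm(y)\le1/K$, and for $K^{-2}\le t\le K^2$ the measure $\mu_t^y$ is within $1/K$ of the Gaussian $v^{-1}\gamma_t(\xi y,\xi\,\cdot)\vol|_Y$.
\end{enumerate}
The points $y$ in (b) are \emph{chart points}. Other scales are defined by rescaling the metric.
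\end{definition}

The affinity $\mathfrak a_t(x,y)=\int\sqrt{p_t(x,\cdot)p_t(y,\cdot)}$ is nondecreasing in $t$. In $\bR^4$ it equals $e^{-|x-y|^2/16t}$. So it recovers bounded distances between chart points, up to an error $o(1)$ as $K\to\infty$. \emph{Distances between chart points are always understood in this sense.} Two charts whose centers have affinity bounded below share all but $o(1)$ of the volume of any bounded ball, and differ there by an isometry of $\bR^4$ up to $o(1)$.

\begin{lemma}\label{lem:charts}
\begin{enumerate}
\item For large $K$, charts can be oriented so that these isometries preserve orientation, naturally under oriented isometries of $M$.
\item For each $\delta>0$ there are $\epsilon,K>0$ with the following property. Suppose $z$ is $K$-flat at scale $1$, $Q_1^+(y)\le\epsilon$, and $\int\sqrt{p_s(y,\cdot)p_1(z,\cdot)}\ge\frac12$ for some $s\in[1,2]$. Then there is a chart point $y'$ within distance $C$ of $z$ with $\|\mu_t^y-\mu_t^{y'}\|\le\delta$ for $\delta\le t\le1/\delta$.
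\item Given $K'$, a $K$-flat point is $K'$-flat at all smaller scales if $K$ is large.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Theorem \ref{thm:flat}, with the trivial twist, to a sequence of counterexamples. Parts (3) and (5) of the theorem give (1) and (2). For (3), fix a large $K_2\le K'$. If the points of the sequence are $K_2$-flat at scale $r$ and $Q_r^\pm\to0$, then the heat kernels of $\bR^4/\Gamma$ are nearly Euclidean at that scale, so $\Gamma$ has no nonzero vector shorter than $r$. Hence there is $m=m(K')\ge2$ such that $K_2$-flatness at scale $r$ and smallness of $Q_r^\pm$ imply $K'$-flatness at all scales in $[r/m^2,r/m]$. Since $Q_r^\pm$ is monotone in $r$, this can be iterated. The first scales are covered by the given chart.
\end{proof}

\section{The surface of planar points}\label{sec:surface}

Let $G=\bZ/p$ act on $M$ as in Theorem D. In this section the scale $r$ is the unit of length.

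\begin{definition}
A $K$-flat point $z$ is \emph{$K$-planar} if its chart can be chosen as follows. For each $g\in G$ with $\|\mu^z_{K^2}-\mu^{gz}_{K^2}\|\le\frac12$ there is $u(g)\in\bR^2\times0$ such that, for every chart point $y$, the estimate (b) holds for $\mu_t^{gy}$ with center $\xi y+u(g)$. Moreover the vectors $u(g)$ are $1/K$-dense in the disc of radius $K/10$.
\end{definition}

\begin{lemma}\label{lem:lattice}
At a $K$-planar point, with $K$ large, there are a lattice $\Lambda\subset\bR^2$ and a surjection $\Lambda\to G$ which on the ball of radius $50$ is injective and is inverse to $u$ up to $o(1)$.
\end{lemma}

\begin{proof}
The map $u$ is additive up to $o(1)$ on $A=\{g:|u(g)|\le100\}$. Choose $g_1,g_2$ with $u(g_j)$ close to an orthonormal basis. Identify two elements of $A$ if they differ by $g_1^kg_2^l$ with $|k|,|l|\le300$. The classes form a finite abelian group, and $u$ induces an almost additive map from it to $\bR^2/\langle u(g_1),u(g_2)\rangle$. Averaging the defect corrects this to a homomorphism. It lifts to an additive map $\iota\colon A\to\bR^2$ close to $u$. The kernel of $\iota$ is a proper subgroup of $G$, hence trivial. Let $\Lambda$ be the preimage of the image of the homomorphism. It is $o(1)$-dense, so it is presented by its vectors of length at most $10$ and the three-term relations among them. Therefore $\iota^{-1}$ extends to $\Lambda$.
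\end{proof}

Let $\Lambda_0$ be the kernel of $\Lambda\to G$. Then $G\subset\bR^2/\Lambda_0$, so each $\alpha$ in the dual lattice $\Lambda_0^*$ restricts to a character $\bar\alpha\in\bF_p$. By the presentation above, the lattices at nearby planar points are canonically identified, and their metrics agree up to a factor $1+o(1)$.

Fix a large $K$; it will be specified in Theorem \ref{thm:strip}. Take a maximal $1$-separated family of orbits of $K$-planar points. The last two coordinates of their charts, on balls of radius $20$, have transition maps within $o(1)$ of isometries of the plane. The standard gluing of almost isometric charts \cite[Appendix 1]{CC} gives a compact surface with boundary $\Sigma_r$, which is locally $o(1)$-close to these discs. Two chart points have nearby images exactly when their orbits are near each other. Triangulate $\Sigma_r$ with bounded geometry and mesh comparable to $1$. Write $|\cdot|$ for the number of top-dimensional cells of a subcomplex, and $B(x,\ell)$ for combinatorial balls. For $K'\gg K$, let $S_r(K')$ be the union of the triangles within distance $1$ of a $K'$-planar point.

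The lattices $\Lambda_0^*$ form a local system on $\Sigma_r$. By Lemma \ref{lem:charts}(1), its orientation system is that of $\Sigma_r$. Let $f$ be a modular symbol. Choose a shortest nonzero vector of $\Lambda_0^*$ at each vertex. If $\alpha,\beta$ are chosen at the ends of an edge $e$, then either $\alpha=\pm\beta$ or they form a basis. Put $\fc(e)=0$ in the first case, and in the second put
\[
\fc(e)=f(\bar\alpha,\bar\beta)\cdot(\text{the orientation }\alpha\wedge\beta).
\]
By \eqref{eq:manin} this is alternating and independent of the signs of $\alpha,\beta$. Three nearly shortest vectors that are distinct up to sign sum to zero after a choice of signs. So the three-term relation says that $\fc$ is a cocycle with coefficients in the orientation system. Other choices of nearly shortest vectors change it by a coboundary.

Let $e^{-\lambda}$ be the length of a shortest vector of $\Lambda_0^*$. Let $\kappa\in[0,\infty]$ be the infimum of $\lambda+\log\max(|\alpha|,|\beta|)$ over the bases with $f(\bar\alpha,\bar\beta)\ne0$. Both functions are Lipschitz on $\Sigma_r$, and $\fc$ is supported in $\{\kappa\le1\}$. Given $\lambda_0$, put
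\[
Z(d)=\{\kappa\le d,\ |\lambda-\lambda_0|\le d\}.
\]
Call a vertex \emph{$b$-generic} if $\Lambda_0$ has no nonzero vector shorter than $b$ and $\Lambda$ is $1/b$-dense.

\begin{lemma}\label{lem:zone}
Given $b$ and $d$, choose $\lambda_0$ large and then $N$ large. If $f$ is $N$-generic, then all vertices of $Z(d)$ are $b$-generic, and $\fc$ is exact on $B(x,d)$ for $x\in Z(d)$.
\end{lemma}

\begin{proof}
On $Z(d)$ there is a basis $\alpha,\beta$ with $f(\bar\alpha,\bar\beta)\ne0$, of lengths at most $e^{-\lambda_0+2d}$, while no nonzero vector is shorter than $e^{-\lambda_0-d}$. Hence nonzero vectors of $\Lambda_0$ have length at least $e^{\lambda_0-2d}$. Nonzero vectors of $\Lambda^*=\{k\alpha+l\beta:k\bar\alpha+l\bar\beta=0\}$ have length at least $c_dNe^{-\lambda_0}$. This proves the first claim. On $B(x,d)$, vectors of length at most $C_de^{-\lambda_0}$ are determined by their characters, so the local system is trivial there. Thus $\fc$ is pulled back from a cocycle on the Farey complex of $\bZ^2$, which is contractible.
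\end{proof}

\section{The Strip Theorem}\label{sec:strip}

\begin{theorem}[Strip Theorem]\label{thm:strip}
There are $\omega>0$ and $K$ such that, with lengths normalized by $r=1/\omega$, the following holds. For each $\eta>0$ there are $\ell$ and $b$ with this property. Given a sign $\pm$ and a simple edge path of length $\ell$ with $b$-generic vertices in $\Sigma_r$, there is a twist with two functions $\rho_j$ and constant at most $10^{-3}$, and a point $x$ that is $\eta$-coherent for $S^\pm$. Moreover $\|\mu_t^x-\mu_t^y\|\le10^{-2}$ for $1\le t\le2$ and some chart point $y$ over a triangle meeting the path.
\end{theorem}

\begin{proof}
We treat $S^+$; reversing the orientation gives $S^-$. Fix a small absolute $\delta$, and take $\epsilon$ from Lemma \ref{lem:charts}(2). We then choose $\omega$ small, an integer $n$ large, $K$ large, $\ell$ large and $b$ large, in this order. In this proof $o(1)$ refers to $\ell\to\infty$.

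Choose a smooth compact domain $J$ with $\{Q_1^+\ge\epsilon\}\subset J\subset\{Q_1^+\ge\epsilon/2\}$, and put $h(x)=\bE_xe^{-\tau_J}$. Then $\Delta h\le h$, with equality off $J$. By \eqref{eq:super}, $h\le2Q_1^+/\epsilon$, so $h\le C/K$ at chart points. Also
\begin{equation}\label{eq:h}
\cG|\nabla h|^2\le h,\qquad\text{because }(1-\Delta)(2h-h^2)\ge2|\nabla h|^2 .
\end{equation}

\smallskip\noindent\emph{Step 1: coordinates on chart points.}
A regular neighborhood of the path is uniformly bi-Lipschitz to a strip, with coordinates $\sigma$ along it and $\zeta$ across it. Let $Y$ be the set of chart points over the strip, including their $G$-translates. Let $Y_0$ be the part over the central third of the first quarter of the strip, omitting the first ten edges. Choose $x_0\in Y_0$ with
\begin{equation}\label{eq:min}
h(x_0)\le2\inf_{Y_0}h .
\end{equation}
Interpolating the first two chart coordinates along the strip gives an equivariant map $\theta\colon Y\to\bR^2/\Lambda_0$. We use the metric on this torus given at $x_0$. Normalize $(\theta,\sigma,\zeta)$ to vanish at $x_0$, to be a fixed multiple of the chart near $x_0$, and to cover the range $|\zeta|\le2$, $\sigma\ge-2$. Between chart points at distance at most $C$, the functions $\sigma,\zeta$ change by $O(\omega)$. The function $\theta$ changes by $O(\omega e^{\sigma/10})$, since the lattice metric changes by a factor close to $1$ along each edge.

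Put $L=\ell/4$. Set $\tilde\theta=\theta\exp(-\min\{(\sigma-1)_+,L\})$. As $b$ is large, we may regard $\tilde\theta$ as $\bR^2$-valued where $|\tilde\theta|\le2$, and we discard the rest of $Y$. Let $\tilde\sigma$ equal $\sigma$ for $\sigma\le1$, equal $1$ on $[1,L+1]$, and increase linearly to $4$ on $[L+1,2L+1]$. The map $(\tilde\theta,\tilde\sigma,\zeta)$ to $\bR^4$ changes by $O(\omega)$ over bounded distances. Where $\tilde\sigma>1$, its first three coordinates change only by $o(1)$. We call them the \emph{slow coordinates}.

Choose a maximal $1$-separated set of points $z_k$ in $Y$ at distance at least $c/\omega$ from $x_0$, and put $r_k=1$. By Lemma \ref{lem:charts}(3), $x_0$ has charts at all scales $2^{-j}/\omega$. Rotate them so that consecutive ones nearly agree. For each $j\ge1$ add a maximal $2^{-j}$-separated set in the annulus with radii $2^{-j}c/\omega$ and $2^{2-j}c/\omega$, and put $r_k=2^{-j}$ there. Let $\Theta_k\in\bR^4\setminus0$ be the coordinates of $z_k$, given in the annuli by the rescaled charts.

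\smallskip\noindent\emph{Step 2: smooth coordinates.}
Fix a smooth probability density $m$ supported in $[\frac1{200},\frac1{100}]$, and a smooth convex function $\beta\ge0$ with zero set $(-\infty,0]$. Define
\[
u_k=\int m(t)\,P_{tr_k^2}\,\mathfrak a_{r_k^2}(\cdot,z_k)\,dt,\qquad a_k=\beta(u_k-h-\tfrac12),\qquad O_k=\{a_k>0\}.
\]
Then $|\Delta u_k|\le Cr_k^{-2}$, the function $a_k$ is smooth, and
\begin{equation}\label{eq:sub}
\Delta a_k\ge-Cr_k^{-2}1_{O_k}.
\end{equation}
A point $y\in O_k$ lies outside $J$. By concavity of the square root, Lemma \ref{lem:charts}(2) applies to it at scale $r_k$. So its heat kernels are $\delta$-close to those of a chart point within $Cr_k$ of $z_k$. This has two consequences. First, if $O_k$ meets $O_l$, then $r_k\asymp r_l$ and $z_k,z_l$ are within $Cr_k$ of each other. Thus the $O_k$ have bounded overlap, and $|\Theta_k-\Theta_l|\le C\omega\min(1,|\Theta_k|)$. Second, if $h(y)\le\frac14$ and $z_k$ is not near the outer edge of our coordinate range, then $u_l(y)\ge0.9$ for some $l$, so $\sum a_l(y)\ge c$.

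Put $\Theta=\sum a_k\Theta_k/\sum a_k$ and $e_k=|\nabla a_k|^2+|\Delta a_k|$. Where $\sum a_k\ge c$ we have
\begin{equation}\label{eq:Theta}
|\nabla\Theta|\le C\omega\min(1,|\Theta|)\sum|\nabla a_k|,\qquad|\Delta\Theta|\le C\omega\min(1,|\Theta|)\sum e_k .
\end{equation}
For the slow coordinates, $\omega$ can be replaced by $o(1)$. It\^o's formula for $a_k$ and $a_k^2$, together with \eqref{eq:sub} and bounded overlap, gives
\begin{equation}\label{eq:kato}
\bE_x\int_0^t\sum_{r_k\asymp s}e_k(X_{t'})\,dt'\le C(1+t/s^2)\qquad\text{for all }x\in M.
\end{equation}

\smallskip\noindent\emph{Step 3: the bundle.}
Choose a smooth map $U\colon\bR^4\setminus0\to SU(2)=S^3$ which is $y/|y|$ near $0$, is independent of $y_3$ for $y_3\ge1$, and equals $1$ outside $\{|y_1|,|y_2|,|y_4|<1,\ y_3>-1\}$. Let $\mathbf A=\chi_0(y_3)U^{-1}dU$, where $\chi_0$ falls from $1$ to $0$ on $[2,3]$. Let $\chi$ fall from $1$ to $0$ on $[\frac1{200},\frac1{100}]$. By Step 2,
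\[
A=\chi(h)\,\Theta^*\mathbf A
\]
extends by zero to a smooth connection form on $M\setminus x_0$. Near $x_0$ it is the gauge transform of $0$ by $U\circ\Theta$. This map has degree $\pm1$ on small spheres, because at very small scales the charts approximate normal coordinates. So $A$ is a smooth connection on an $SU(2)$-bundle $E$ over $M$ with $c_2(E)=\pm1$. Replacing $U$ by $U^{-1}$ changes the sign. Since $\widehat A(M)=0$, the index theorem gives, for one of the two choices, a nonzero harmonic section $\psi$ of $S^+\otimes E$. Thus
\begin{equation}\label{eq:lich}
\mathcal E:=\int|\nabla^A\psi|^2+\tfrac14R|\psi|^2\le C\int|F_A|\,|\psi|^2 .
\end{equation}

Write $F_A=F_1+F_2$ with $F_2=\chi(h)\Theta^*F_{\mathbf A}$. Let $O$ be the union of the $O_k$ with $\tilde\sigma(z_k)\ge\frac54$. Every term of $F_2$ contains the differential of a slow coordinate. By \eqref{eq:sub}, $\int|\nabla a_k|^2u^2\le C\int_{O_k}(|\nabla u|^2+u^2)$ when $r_k=1$. With Kato's inequality this yields
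\begin{equation}\label{eq:F2}
\int|F_2|\,|\psi|^2\le o(1)\Bigl(\mathcal E+\int_O|\psi|^2\Bigr).
\end{equation}

The form $F_1$ is supported in $T=\{\frac1{200}\le h\le\frac1{100}\}\cap\operatorname{supp}\Theta^*\mathbf A$, and
\[
|F_1|\le C\omega\Bigl(|\nabla h|^2+1_T\sum|\nabla a_k|^2\Bigr).
\]
We claim that $\cG|F_1|\le C\omega h$. By \eqref{eq:h} and $\bE e^{-\tau_T}\le200h$, it suffices to bound $\cG(1_T\sum|\nabla a_k|^2)$ by an absolute constant. For the terms with $r_k\ge c$ this is \eqref{eq:kato}. Let $V$ be the sum of the other terms. It is bounded, since $x_0\notin T$. Start at $y\in T\cap O_k$ with $r_k<c$. Stop at time $r_k^2$, or when $h$ reaches $\frac14$, or when $\log|\Theta|$ has changed by $1$. Until then only scales comparable to $r_k$ occur, so the expected integral of $V$ is at most $C$. The second event has probability at most $\frac18$. The third has probability at most $C\omega$, by \eqref{eq:Theta} and \eqref{eq:kato}. Up to mass $2\delta$ we have $\mu^y_{r_k^2}\le C_\omega\mu^{x_0}_{r_k^2/\omega^2}$, and $P_th(x_0)\le Ce^t/K$. So $h(X_{r_k^2})\le10^{-3}$ with probability at least $\frac34$, and from such a point $\bE e^{-\tau_T}\le\frac15$. Therefore
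\[
\sup\cG V\le C+(\tfrac18+C\omega+\tfrac14+\tfrac15)\sup\cG V .
\]
This proves the claim. By \eqref{eq:form},
\begin{equation}\label{eq:F1}
\int|F_1|\,|\psi|^2\le C\omega\Bigl(\mathcal E+\int h|\psi|^2\Bigr).
\end{equation}

\smallskip\noindent\emph{Step 4: the set $J$ costs energy.} We prove
\begin{equation}\label{eq:gain}
\int h|\psi|^2\le C\mathcal E,\qquad C\text{ independent of }\omega .
\end{equation}
The \emph{core} is the closure of the union of the $O_k$ with $r_k<1$. Let $h_0=\bE e^{-\tau_{\rm core}}$. Split $J$ into $J_1=J\cap\{h_0\le\epsilon/10\}$ and $J_2=J\setminus J_1$, and put $h_j=\bE e^{-\tau_{J_j}}$. Then $h\le h_1+h_2$ and $h_2\le Ch_0$.

Define $Q^A$ like $Q_1^+$, using the operator norm of the kernel of $(1+\nabla^{A*}\nabla^A+R/4)^{-1}$. Schur's test gives $\int Q^A|\psi|^2\le\mathcal E$. Off the core, \eqref{eq:h}, \eqref{eq:Theta} and \eqref{eq:kato} bound the potentials of $|A|^2$ and $|\operatorname{div}A|$ by $C\omega^2$ and $C\omega$. By It\^o's formula, the holonomy of $A$ along paths avoiding the core, up to an exponential time, differs from $1$ by $C\omega$ in the mean. So $Q^A\ge\epsilon/2-C\omega-2h_0\ge\epsilon/5$ on $J_1$. As in \eqref{eq:super}, $Q^A\ge\epsilon h_1/5$ everywhere. It remains to show, for $u=|\psi|$, that
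\begin{equation}\label{eq:h2}
\int h_2u^2\le C\int|\nabla u|^2+\int h_1u^2 .
\end{equation}

We use the spectral inequality $\iint p_t(x,y)|u(x)-u(y)|^2\le2t\int|\nabla u|^2$. Let $v$ be the normalizing volume of the chart at $x_0$, in our present units. Let $B_0$ be a ball of chart points of radius $C/\omega$ about $x_0$. Let $s$ be the least number such that $u\le s$ on $B_0$ outside a set of volume $cv$. For $1\le t\le2$, the measure $\mu_t^y$ of a point $y$ of the core is close to a Gaussian centered well inside $B_0$, by Lemma \ref{lem:charts}(2). So it gives mass at least $\frac12$ to $\{u\le s\}$. Hence $\cG1_{\{u\le s\}}\ge ch_0\ge ch_2$, and
\begin{equation}\label{eq:h2a}
\int h_2u^2\le C\int|\nabla u|^2+2s^2\int h_2 .
\end{equation}
The same description of $\mu^y_t$ and the semigroup law give $\cG(x_0,\cdot)\ge c_\omega/v$ on the core. By superharmonicity such a bound holds on $J_2$ too. Integrating it against the equilibrium measure of $J_2$ gives
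\begin{equation}\label{eq:h2b}
\int h_2\le C_\omega\,v\,h(x_0).
\end{equation}
Now consider the points of $Y_0$ in this chart within distance $n/\omega$ of $x_0$. They have volume at least $cnv$. By \eqref{eq:min} and \eqref{eq:h2b}, for large $n$ we have $h_1\ge h(x_0)/4$ on half of them by volume. Their heat kernels at time $(n/\omega)^2$ give mass at least $c_{n,\omega}$ to $B_0\cap\{u\ge s\}$. Therefore
\[
nv\,h(x_0)\,s^2\le C\int h_1u^2+C_{n,\omega}\,h(x_0)\int|\nabla u|^2 .
\]
Combine this with \eqref{eq:h2a} and \eqref{eq:h2b}, taking $n\gg C_\omega$ and then $K$ so large that $h(x_0)$ is small. This proves \eqref{eq:h2} and \eqref{eq:gain}.

For small $\omega$, inequalities \eqref{eq:lich}--\eqref{eq:gain} give
\begin{equation}\label{eq:small}
0<\mathcal E+\int h|\psi|^2\le o(1)\int_O|\psi|^2 .
\end{equation}

\smallskip\noindent\emph{Step 5: untwisting.}
Cut the part of the three slow coordinates with $\frac32\le y_3\le\frac72$ into small boxes by much thinner walls. Let both sizes tend to zero slowly with $\ell$. Let $O'$ be the union of the $O_k$ with $\Theta_k$ in a wall of doubled thickness. By averaging over translates of the grid, we arrange that $\int_{O'}|\psi|^2\le o(1)\int_O|\psi|^2$. Let $\Omega$ be $\{h<\frac1{200}\}$ with the preimage of the walls removed.

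Before the first wall, the gauge transformation $U\circ\Theta$ removes $A$. In each box, freeze the slow coordinates and remove the $\zeta$-component of $\mathbf A$ by integrating inward from both sides of the strip. The two gauges differ on $\{\zeta=0\}$ by a constant matrix. Let $\widehat\Omega$ be the covering, with free deck group, that records the crossings of $\{\zeta=0\}$ in the various boxes. On $\widehat\Omega$ we have trivialized $E$, and the remaining connection form $A'$ satisfies
\[
|A'|^2+|\operatorname{div}A'|\le o(1)\sum_{r_k=1}e_k .
\]
Take $\rho_1=\sin\vartheta$ and $\rho_2=\cos\vartheta$. Here $\vartheta$ is a fixed bump function of $\zeta$ on the boxes, equal to $\pi/2$ near $\zeta=0$, and is zero elsewhere. By \eqref{eq:Theta} and \eqref{eq:kato} this is a twist with constant $C\omega$.

Let $\cT^A$ be the damped transport for $A$. The spectral theorem gives $\int\bE_x|\cT_t^A\psi(X_t)-\psi(x)|^2dx\le2t\mathcal E$. Together with \eqref{eq:small}, this provides $x\in O$ such that, after normalizing $|\psi(x)|=1$,
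\[
h(x)+\bE_x\int_0^\infty e^{-t}\Bigl(|\nabla^A\psi|^2+(R+1_{O'})|\psi|^2+|\cT^A_t\psi-\psi(x)|^2\Bigr)(X_t)\,dt=o(1).
\]
In particular $\cG1_{O'}(x)=o(1)$. By \eqref{eq:sub}, the sum of the $a_k$ defining $O'$ is at most $C\cG1_{O'}$, and it is at least $c$ on the removed walls. So the exit time from $\Omega$ satisfies $\bE_xe^{-\tau}\le200h(x)+C\cG1_{O'}(x)=o(1)$. By \eqref{eq:kato}, $A'$ has a negligible effect on transport and on the energy of bounded sections. Take the component of $\psi$ on $\widehat\Omega$ that is larger at $x$, normalize it there, and retract it to the unit ball. This spinor shows that $x$ is $o(1)$-coherent. The last assertion holds because $x\in O$.
\end{proof}

\begin{corollary}\label{cor:dich}
For each $K'\gg K$ there is $w$ such that for each $\ell_1$ there are $\ell_2,b$ with the following property. Every edge path of diameter at least $\ell_2$ in $\Sigma_r$ with $b$-generic vertices contains a vertex $x$ that is either
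\begin{itemize}
\item \emph{thin}: $|B(x,\ell_1)|\le w\ell_1$; or
\item \emph{wide}: $B(x,\ell_1)\subset S_r(K')$ and $|B(x,\ell_1)|\le C\ell_1^2$.
\end{itemize}
\end{corollary}

\begin{proof}
Take a sequence of paths with $\ell_2,b\to\infty$. We first find a coherent point. Fix $\eta^-$ and the corresponding length $\ell^-$. Theorem \ref{thm:strip} gives $x^+$, which is $\eta^+$-coherent for $S^+$ with $\eta^+$ arbitrarily small. Applied to an adjacent subpath of length $\ell^-$, it gives $x^-$, which is $\eta^-$-coherent for $S^-$. After translating by $G$, the two are joined by a chain of at most $C\ell^-$ charts.

Suppose a measure dominates a multiple of the volume on half of a unit ball in one chart. By (b) and the symmetry of $p_t$, its heat evolution does the same in the next chart. Hence, for $1\le t\le2$, half of the mass of $\mu_t^{x^-}$ is dominated by $C'\mu^{x^+}_{s+t}$, where $C'$ and $s$ depend only on $\ell^-$. So some chart point is $\sqrt{\eta^-}$-coherent for both signs. The fiber product of the two twists is a twist. Let $\eta^-\to0$. In the ultraproduct we obtain a coherent chart point, and by moving along Brownian motion, a coherent regular one.

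Apply Theorem \ref{thm:flat}, and return to the unit $r=1$. The set $Y$ contains all but a small part of the chart, and therefore of every chart at finite distance in $\Sigma_r$, up to translation by $G$. On these charts the heat kernels of $\bR^4/\Gamma$ are nearly Euclidean at all points and over a long range of times. So $\Gamma$ is discrete, and the charts are nearly isometric to embedded balls. The elements of $G$ preserving $Y$ induce a closed abelian group $H$ of oriented isometries of $\bR^4/\Gamma$. Let $\widehat H\subset\mathrm{Isom}^+(\bR^4)$ be the group of their lifts. The part of $\Sigma_r$ at finite distance maps to $\bR^4/\widehat H$. This map is locally almost isometric. It is also coarsely injective, because points with nearby images have overlapping charts modulo $G$. In particular the path goes to infinity in $\bR^4/\widehat H$.

The lattices $\Lambda$ become dense. An infinitesimal vector of $\Lambda$ gives an isometry all of whose powers move a unit ball very little, so it gives the identity. Thus $\Lambda\to G$ induces a continuous homomorphism $\bR^2\to H$. By Lemma \ref{lem:lattice} its image is open. It is injective and proper, since the nonzero vectors of $\Lambda_0$ are infinitely long. So the identity component of $\widehat H$ is $\bR^2$, acting properly. It is central, because the commutators of $\widehat H$ lie in the discrete group $\Gamma$. In suitable coordinates on $\bR^2\times\bC$ it therefore acts by
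\[
u\cdot(y,z)=(y+u,e^{i\nu(u)}z),\qquad\nu\text{ linear}.
\]
If $\nu\ne0$, then $\widehat H$ is generated by $\bR^2$ and a finite group of rotations of $\bC$. If $\nu=0$, it is the product of $\bR^2$ with a discrete, non-cocompact group of oriented isometries of $\bC$. In either case, as the base point goes to infinity in $\bR^4/\widehat H$, the group converges to a translation group $\bR^2$ or $\bR^2\times w'\bZ$.

In the first case, or if $w'\ge w_0(K')$, parts (1), (2) and (4) of Theorem \ref{thm:flat} show that the points of $Y$ far along the path are $K'$-planar. So a distant vertex is wide. If $w'<w_0(K')$, coarse injectivity shows that a distant vertex is thin, with $w=Cw_0(K')$.
\end{proof}

\section{Proof of Theorem D}\label{sec:flux}

The constants below are chosen in this order: the flatness levels, the lengths $\ell_j$ and $b$, then $d\gg\ell_j$. Finally $\lambda_0$ and $N$ are chosen by Lemma \ref{lem:zone} for $b$ and $4d$. None depends on $M$, $p$ or $r$. Let $f$ be $N$-generic.

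\begin{lemma}\label{lem:short}
For each $K'\gg K$ there are $K''$ and $\ell_2$ such that each $\Sigma_r$ has a subcomplex $V=V_r(K')\subset S_r(K')$, a union of triangles, with the following properties. Its interior contains $S_r(K'')$, and every component of $\partial V$ that meets $Z(3d)$ has diameter at most $\ell_2$.
\end{lemma}

\begin{proof}
Take $w$ from Corollary \ref{cor:dich}, and minimize $|\partial V|-|V|/(10w)$ over $V\subset S_r(K')$. Suppose $x$ is wide but not interior to $V$. Let $m(j)\ge1$ count the triangles of $B(x,j)$ missing from $V$. Adding them cannot lower the functional, so $m(j)\le Cw\,(m(j+1)-m(j))$ for $j<\ell_1$. This exponential growth contradicts $m(\ell_1)\le C\ell_1^2$ when $\ell_1$ is large. So wide vertices are interior. They include those of $S_r(K'')$ for large $K''$.

A long boundary component meeting $Z(3d)$ must then contain a thin vertex $x$. Choose $j\in[\ell_1/2,\ell_1]$ with $|\partial B(x,j)\setminus\partial\Sigma_r|\le Cw$, and delete $V\cap B(x,j)$. The functional changes by at most $Cw-\ell_1/2+\ell_1/10<0$, a contradiction.
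\end{proof}

Call the boundary components meeting $Z(3d)$ \emph{short}. Let $V$ be any union of triangles in which these have diameter much less than $d$. A \emph{cut} is a function $\phi$ from its vertices to $\{0,1\}$ which is constant on each short component and which, on $\{\kappa\le d\}$, equals $0$ where $\lambda<\lambda_0-d$ and $1$ where $\lambda>\lambda_0+d$. Cuts exist. Define
\[
\Flux(V)=\langle\delta\phi\cup\fc,[V]\rangle .
\]
The cocycle $\fc$ is exact on short components, by Lemma \ref{lem:zone}. So Stokes' formula shows that the flux depends neither on $\phi$ nor on the choice of nearly shortest vectors. For the same reason it is unchanged when $\lambda$ and $\kappa$ are altered by a bounded amount.

\begin{lemma}\label{lem:nested}
Fix $K'''$ and $\ell_2$. Let $V_1\subset\operatorname{int}V_2$ have short components of diameter at most $\ell_2$, and suppose $S_r(K''')\subset\operatorname{int}V_1$. Then $\Flux(V_1)=\Flux(V_2)$.
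\end{lemma}

\begin{proof}
Let $V$ be the closure of $V_2\setminus V_1$. Flux is additive, so we must show that $\Flux(V)=0$. Choose a cut on $V$ for which $\delta\phi$ has the fewest nonzero edges. The flux is the sum of the periods of $\fc$ on the curves dual to $\delta\phi$.

Suppose such a curve meets the support of $\fc$ and has large diameter. It meets $Z(d+1)$, so Corollary \ref{cor:dich}, for the level $K'''$ and a radius $\ell_3\gg w\ell_2$, gives a thin or wide vertex $x$ next to it. It is not wide, since $x\notin\operatorname{int}V_1$. As $\ell_3\ll d$, at most one of the two values of $\phi$ is prescribed anywhere in $B(x,\ell_3)$. Choose $j\in[\ell_3/3,2\ell_3/3]$ such that the annulus of width $\ell_2+2$ outside $B(x,j)$ has at most $Cw\ell_2$ triangles. Give $\phi$ a permitted constant value on $B(x,j)$ and on the short components meeting it. This removes at least $c\ell_3$ edges from $\delta\phi$ and adds at most $Cw\ell_2$, a contradiction.

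So each curve meeting the support of $\fc$ has bounded diameter. It cannot end on a short component, so it is closed. Its period vanishes by Lemma \ref{lem:zone}.
\end{proof}

\begin{proof}[Proof of Theorem D]
Choose $K\ll K_a\ll K_b$. Both $V_r(K_b)$ and $V_{2r}(K_b)$ consist of points that are very nearly planar at scale $r$. So they embed in the interior of $V_r(K_a)$. For the second, the embedding comes from gluing the chart transitions. It is uniformly bi-Lipschitz, and may be taken simplicial after a bounded subdivision. It identifies the lattices and shifts $\lambda$ by about $\log2$. Both images contain $S_r(K''')$ in their interiors for large $K'''$. Lemma \ref{lem:nested} gives
\[
\Flux V_r(K_b)=\Flux V_r(K_a)=\Flux V_{2r}(K_b).
\]
Thus $\Flux V_r(K_b)$ is the same for all $r\in2^{\bZ}$. For large $r$ the heat kernels are nearly constant, there are no flat points, and the flux is zero.

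For small $r$, a planar point lies within $C_pr$ of a fixed point. After rescaling, the action there is arbitrarily close to the linear one on $\bC^2$ with weights $(a_j,b_j)$. The orbit of a planar point $(z_1,z_2)$ fills out the torus with radii $|z_1|,|z_2|$. So $\Sigma_r$ lies in a disjoint union of quadrants, one for each fixed point. The lattice $\Lambda_0^*$ has a nearly orthogonal basis $\alpha,\beta$, with lengths comparable to $r/|z_1|$ and $r/|z_2|$, and $(\bar\alpha,\bar\beta)=(a_j,b_j)$. Only $\pm\alpha$ and $\pm\beta$ can be shortest vectors.

If $f(a_j,b_j)=0$, then $\fc$ vanishes on this quadrant. Otherwise, as in Lemma \ref{lem:zone}, all the tori in the range defining $Z(4d)$ are large and are densely filled by their orbits. So this whole range lies in $V_r(K_b)$. A level curve of $\lambda$ runs across it from $|z_1|\gg|z_2|$ to $|z_1|\ll|z_2|$, and the shortest vector changes from $\alpha$ to $\beta$. The contribution is $f(a_j,b_j)$, times a sign which is the same for all $j$ because the orientation comes from $M$. Hence $\sum_jf(a_j,b_j)=0$.
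\end{proof}

\appendix
\section{Proof of the Flat Limit Theorem}\label{app}

\subsection{Two estimates for the Brownian bridge}
Let $\cK_t$ be the kernel of $e^{-tD^2}$ on $S^+$, and put $\Pi_t=\cK_t/p_t$, so that $|\Pi_t|\le1$. Set
\[
q_t(x)=1-\int|\Pi_t(x,\cdot)|^2d\mu_t^x .
\]
The Markov property gives $q_t\le2e^{t/r^2}Q_r^+$.

\begin{lemma}\label{lem:bridge}
For $0<s\le t/2$ and $L\ge1$:
\begin{enumerate}
\item[(a)] $\bE_x\|\mu^{X_s}_{t-s}-\mu_t^x\|\le C(s/t+q_t(x))^{1/2}$;
\item[(b)] $|\log p_s(x,X_s)-\log p_t(x,X_t)|\le L$ outside probability $Cq_t(x)+C(1+\log(t/s))/L$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\varphi_s=e^{-sD^2}\varphi$ we have $|D\varphi_t|^2\le4P_{t-s}|\nabla\varphi_s|^2\le-2\partial_sP_{t-s}|\varphi_s|^2$. Hence $t|D\varphi_t|^2\le2P_t|\varphi|^2$. By duality $\int|D\cK_t|^2p_t^{-1}dy\le C/t$. Here $D$ may act in either variable, since it commutes with $e^{-tD^2}$. From $\nabla\log p\cdot\Pi=D\cK/p-D\Pi$ we get, for gradients in either variable,
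\begin{equation}\label{eq:fisher}
\int|\Pi_t|^2|\nabla\log p_t|^2d\mu_t^x\le\frac Ct+C\int|\nabla\Pi_t|^2d\mu^x_t .
\end{equation}
In either variable $(\Delta-\partial_t)(|\cK|^2/p)\ge2p|\nabla\Pi|^2$. Therefore both
\[
\bE\int_0^t|\nabla_1\Pi_{t-u}|^2(X_u,X_t)\,du\quad\text{and}\quad\bE\int_0^t|\nabla_2\Pi_u|^2(x,X_u)\,du
\]
are at most $q_t(x)$. Given $X_t$, the norms $|\Pi_{t-u}(X_u,X_t)|$ and $|\Pi_u(x,X_u)|$ are submartingales, for increasing and decreasing $u$ respectively. They are bounded by $1$ and start at $|\Pi_t(x,X_t)|$. So both stay above $\frac12$ outside probability $Cq_t(x)$.

Given $X_t$, the path has drift $2\nabla_1\log p_{t-u}(X_u,X_t)$. Switch it off when the first norm falls to $\frac12$. By Girsanov's theorem and \eqref{eq:fisher}, the resulting law on $[0,s]$ has mean relative entropy at most $C(s/t+q_t)$ with respect to Brownian motion. Pinsker's inequality gives (a). In reversed time, $\log p_u(x,X_u)$ has drift $|\nabla_2\log p_u|^2$, and its quadratic variation grows at twice that rate. Stopping in the same way gives (b).
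\end{proof}

\subsection{Proof of Theorem \ref{thm:flat}}
We begin with an observation. Let $y$ be coherent. Suppose that, at an exponential time of mean $r^2$, the lifted path lies with probability $1-\delta$ in a set on which the covering is injective. Then $\varphi$ descends to a measurable spinor on the image of this set. Applying $\cG_r^\pm$ to it gives
\begin{equation}\label{eq:sheet}
Q_r^\pm(y)\le2\delta .
\end{equation}
In particular $q_t(x)\to0$ as $t\to0$, since $x$ is regular.

\smallskip\noindent\emph{Step 1: the normalization.}
Given $\delta$, take $t$ small and $s\ll t$. Let $Y'$ be the set of $y$ with $\|\mu^y_{t-s}-\mu^x_t\|\le\delta$, and let $v$ be its volume. By Lemma \ref{lem:bridge}(a), $\mu_s^x(Y')\ge1-\delta$. So $p_s(x,\cdot)\ge\delta/v$ outside $\mu_s^x$-mass $2\delta$. The average of $p_{t-s}(y,\cdot)$ over $Y'$ is at most $1/v$ and is $\delta$-close to $p_t(x,\cdot)$. So $p_t(x,\cdot)\le2/v$ outside $\mu_t^x$-mass $2\delta$. By Lemma \ref{lem:bridge}(b), $vp_t(x,\cdot)$ is finite and nonzero outside mass $C\delta$, and different choices of $\delta,s,t$ give values of $v$ with finite ratios. Fix one, and put $\mathfrak m=\vol/v$ on $M$ and on $\widehat\Omega$. Let $\hat\mu_t$ be the law of $\widehat X_t$, killed on leaving $\widehat\Omega$. By regularity, the absolutely continuous part of $\hat\mu_t$ has mass tending to $1$ as $t\to0$.

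\smallskip\noindent\emph{Step 2: an action of $\bR^4$.}
Let $w\ge w_0$ be the Neumann and Dirichlet Green functions of $1-\Delta$ on $(\widehat\Omega,\mathfrak m)$ with pole at the lift of $x$. Testing their equations gives
\begin{equation}\label{eq:hardy}
\int|\nabla\log w|^2u^2\le C\|u\|_{H^1}^2,\qquad\int w\,|\nabla(w_0/w)|^2+\int(w-w_0)\le2\,\bE_xe^{-\tau}=0 .
\end{equation}
Let $\varphi^\pm$ be the spinors given by coherence. Put $N_c=\{w\ge c,\ w_0\ge w/2,\ |\varphi^\pm|\ge\frac12\}$ and $\cW=\bigcup_{c>0}N_c$. Then $\mathfrak m(N_c)\le1/c$. Since $S^\pm$ are quaternionic lines, $\varphi^\pm$ determine orthonormal frames of $S^\pm$ and an oriented orthonormal frame $e_1,\dots,e_4$ of the tangent bundle on $N_c$. By coherence, the integrals over $N_c$ of $R$ and of the squared covariant derivatives of these frames vanish in the limit.

Let $\cA$ be the algebra of sequences of functions in $H^1_0(\widehat\Omega)$ that are bounded in $L^\infty$ and in $H^1$ and are supported in some $N_c$. Its closure $\cH$ in $L^2(\cW)$ is the $L^2$ space of a sub-$\sigma$-algebra. Let $\mathcal Q$ be the lower semicontinuous relaxation to $\cH$ of $\lim\int|\nabla u|^2$, and let $\mathcal L$ be its generator. For $u\in\cA$, let $\partial_ju$ be the orthogonal projection of the sequence $e_j(u)$ to $\cH$. Integration by parts shows that the $\partial_j$ are well-defined skew-symmetric derivations. In the frames, spinors are elements of $\cA\otimes\bC^4$, and $D$ projects to the symmetric operator $\mathbf D=\sum e_j\cdot\partial_j$. The Lichnerowicz formula gives, for such a spinor,
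\begin{equation}\label{eq:energy}
\lim\int|\nabla\psi|^2=\lim\int|D\psi|^2\ge\|\mathbf D\psi\|^2 .
\end{equation}

We claim that for $\chi\in\cA\otimes\bC^4$ and $\delta>0$ there is $\psi\in\cA\otimes\bC^4$ with
\begin{equation}\label{eq:solve}
\lim\|(D\pm i)\psi-\chi\|_{L^2}\le\delta .
\end{equation}
On each sheet over $\{\rho_j>0\}$, apply the resolvent $(D\pm i)^{-1}$ of $M$ to $\rho_j\chi$ and multiply by $\rho_j$. The sum over sheets and over $j$ is a parametrix on $\widehat\Omega$. By \eqref{eq:form} and the bound on the constant of the twist, its error has norm less than $\frac12$. So there is an exact solution $\psi$ on $\widehat\Omega$, bounded in $H^1$. We multiply it by three cutoffs. The first is a slowly varying function of $\log w$, and has small error by \eqref{eq:hardy}. The second removes $\{|\psi|\ge2L\}$, where $L$ is large and chosen so that $\psi$ has little energy on $\{L\le|\psi|\le2L\}$. The third is a function of $w_0/w$ and $|\varphi^\pm|$, and has no error in the limit. This proves the claim.

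By \eqref{eq:solve}, $\mathbf D$ is essentially self-adjoint. By \eqref{eq:energy} and \eqref{eq:solve}, the closed forms $\mathcal Q\otimes1$ and $\|\mathbf D\cdot\|^2$ coincide. So $\mathbf D^2=\mathcal L\otimes1$. The $\partial_j$ are linear combinations of the entries of $\mathbf D$. Hence they commute with $\mathcal L$ and are bounded on its bounded spectral subspaces. Expanding $\mathbf D^2$ gives
\[
[\partial_j,\partial_k]=0,\qquad\mathcal L=-\sum\partial_j^2 .
\]
These commuting skew-adjoint derivations generate an action $T_y$ of $\bR^4$ by measure-preserving automorphisms, and $e^{-t\mathcal L}=\int\gamma_t(y)T_y\,dy$.

The Dirichlet semigroup and resolvent of $\widehat\Omega$ preserve the functions carried by $\cW$, since $w_0$ is a supersolution. They send bounded integrable functions to $H^1$-bounded ones, and the cutoffs above approximate these in $H^1$ by elements of $\cA$. So they map $L^2(\cW)$ into $\cH$. By the variational description of the resolvent, the limit semigroup on $\cH$ is $e^{-t\mathcal L}$. This semigroup conserves mass. The absolutely continuous part of $\hat\mu_t$ is carried by $\cW$, because $w_0\mathfrak m=\int e^{-t}\hat\mu_t\,dt$. With Step 1, it follows that each $\hat\mu_t$ is a probability measure with an $\cH$-measurable density.

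\smallskip\noindent\emph{Step 3: transitivity.}
Let $u\in\cH$ be bounded. By Lemma \ref{lem:bridge}(a) and regularity, $(e^{-t\mathcal L}u)(\widehat X_s)$ converges in probability to a constant as $s\to0$. The same then holds for every bounded $u\in\cH$ on which $T_y$ acts continuously in $L^\infty$. The limit is a character $\mathrm{ev}$ of the algebra of such $u$. Put $F_u(y)=\mathrm{ev}(T_yu)$. The map $u\mapsto F_u$ is multiplicative and equivariant, and
\[
\int u\,d\hat\mu_t=\mathrm{ev}(e^{-t\mathcal L}u)=\int F_u\gamma_t .
\]
So it identifies the von Neumann algebra generated by $\cA$ with a translation-invariant subalgebra of $L^\infty(\bR^4)$. Such a subalgebra is $L^\infty(\bR^4/\Gamma_0)$ for a closed group $\Gamma_0$ of translations. Under this identification $\mathfrak m$ is a Haar measure, and $\hat\mu_t$ is the heat kernel at the origin.

\smallskip\noindent\emph{Step 4: conclusion.}
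Almost every $y\in\cW$ is coherent and regular, so Steps 1--3 apply to it, with some normalization $v_y$. Call $y$ good if $v_y/v$ is finite and nonzero. By Lemma \ref{lem:bridge}(a) the good points have positive measure. If the heat kernel of $y$ charges the good points, then $y$ is good. So the other points form an invariant set for a symmetric ergodic semigroup, and this set is null. At good points the heat kernel has an $\cH$-measurable density. Testing against a countable dense subset of $\cH$ shows that, almost everywhere, it is the heat kernel of $\bR^4/\Gamma_0$. Remove the exceptional null set from $\cW$, add the lift of $x$, and let $Y$ be the image in $M$.

A deck transformation taking one point of $\cW$ to another takes the heat kernels of the first to those of the second. So it preserves $\cW$, $\cH$ and $\mathcal L$, and induces an isometry of $\bR^4/\Gamma_0$. By regularity this isometry is nontrivial if the deck transformation is. Let $\Gamma$ be the group of lifts of these isometries. It is discrete modulo $\Gamma_0$, since the heat kernels on $M$ have finite densities. Summing over the deck group gives (1), and the same argument gives (2). For $u$ in the range of the semigroup, the limiting energy equals $\mathcal Q(u)=\sum\|\partial_ju\|^2$. Hence $e_j(u)$ converges strongly to $\partial_ju$. This gives (3), and shows that $\Gamma$ preserves orientation. Part (4) follows from \eqref{eq:sheet}.

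For (5), we have $q_t(y)=0$ for all $t$. By Step 1 the measures $\mu_t^y$ have finite nonzero densities for a single normalization. This must be $v$, since $\mu_s^y(Y)>0$. As $Y$ is invariant, $\mu_u^y(Y)$ does not depend on $u>0$. Let $u\to0$ in Lemma \ref{lem:bridge}(a), on the event $X_u\in Y$. We see that $\mu_t^y$ is a limit of heat kernels of $\bR^4/\Gamma$. Their centers converge to the required point $y'$. \hfill$\Box$

\end{document}
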